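\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{define}[theorem]{Definition}

\newcommand{\gl}{\mathcal{G}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\tU}{\mathsf{U}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tH}{\mathsf{H}}
\newcommand{\tO}{\mathsf{O}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}

\title{Laminar free fillings of punctured torus bundles\\ and the Weeks manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We determine exactly which Dehn fillings of orientable hyperbolic once punctured torus bundles contain an essential lamination. In particular we prove that the Weeks manifold, the closed orientable hyperbolic $3$-manifold of least volume, contains none.

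Essential laminations were introduced by Gabai and Oertel \cite{GO} as a common generalization of incompressible surfaces and Reebless foliations. A lamination is {\em essential} if no leaf is a sphere or a torus bounding a solid torus, and its completed complement is irreducible with incompressible and end incompressible boundary. A closed manifold containing one is covered by $\RR^3$. A manifold containing none is {\em laminar free}.

Brittenham \cite{Br} found laminar free Seifert fibered spaces covered by $\RR^3$; see also Naimi \cite{Na}. Hyperbolic examples came later. Roberts, Shareshian and Stein \cite{RSS} found fillings of punctured torus bundles without Reebless foliations. Fenley \cite{Fe} then proved that, for the monodromy
$\left[\begin{smallmatrix} m&-1\\ 1&0\end{smallmatrix}\right]$ with $m\le -4$, the fillings at distance one from the degeneracy slope are laminar free. He asked whether his methods apply to all hyperbolic monodromies of negative trace. As far as we know, his have remained the only known laminar free closed hyperbolic manifolds.

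The Weeks manifold is the filling $p/q=5/2$ for the excluded value $m=-3$; see \cite{Et}. Calegari and Dunfield \cite{CD} showed that it has no taut foliation and no pseudo-Anosov flow. Kuessner \cite{Ku}, building on their work and on work of Agol and of Li, showed that it has no tight and no transversely orientable essential lamination.

To state the result, put
$$R=\begin{bmatrix}1&1\\0&1\end{bmatrix},\qquad L=\begin{bmatrix}1&0\\1&1\end{bmatrix}.$$
Up to conjugacy, a hyperbolic matrix in $SL_2(\ZZ)$ is $A=\pm w$, where $w$ is a positive word containing both $R$ and $L$. We regard $w$ as a cyclic word. Let $N$ be the punctured torus bundle with monodromy $A$. In section \ref{group} we fix a basis $\tau,\gamma$ of $\pi_1(\partial N)$. The curve $\gamma$ bounds the fiber, and the degeneracy locus is two copies of $\tau$ if $A=w$ and one copy of $\tau^2\gamma$ if $A=-w$. For coprime $p,q$ with $p\geq 0$, let $M_{p/q}$ be the filling of $N$ along $\tau^p\gamma^q$.

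\head{Main Theorem:} {\em The manifold $M_{p/q}$ is laminar free if and only if one of the following holds for some $a\ge1$ and $b,c\ge 0$.
\begin{itemize}
\item[1)] $A=-w$, $|p-2q|\le 1$, and $w$ is $R^aL$, $RL^a$ or $RLRL$.
\item[2)] $A=-w$, $(p,q)=(1,0)$, and $w$ is $R^aLR^bL^c$ or $R^aLR^bLR^cL$; or $A=-w$, $(p,q)=(1,1)$, and $w$ is one of these words with $R$ and $L$ exchanged.
\item[3)] $A=w$, $(p,q)=(1,0)$, and $w$ is $R^aLR^bL^c$ or $L^aRL^bR^c$.
\end{itemize}
None of the manifolds in 2) and 3) is hyperbolic.}
\medskip

Fenley's monodromies are $-R^aL$ and its mirror image $-RL^a$, with $a=-m-2\ge2$. So his examples extend to an infinite family for exactly two further bundles, $-RL$ and $-RLRL$. The first is the case $m=-3$.

\head{Corollary:} {\em The Weeks manifold has no essential lamination.}
\medskip

For $A=-RLRL$ we have $H_1(M_{p/q})=\ZZ_3\oplus\ZZ_3\oplus\ZZ_p$, and all but finitely many fillings are hyperbolic \cite{Th}. The groups in \cite{Fe} have two generators. Taking $p$ to be an odd multiple of $3$ gives:

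\head{Corollary:} {\em There are infinitely many laminar free closed hyperbolic $3$-manifolds whose fundamental group has rank three.}
\medskip

A manifold containing a genus one fibered knot is a filling with $p=1$ of a punctured torus bundle, and if the manifold is hyperbolic then so is the monodromy. The cases of 1) with $p=1$ also appear in 2). Hence:

\head{Corollary:} {\em Every closed orientable hyperbolic $3$-manifold containing a genus one fibered knot has an essential lamination.}
\medskip

As in \cite{RSS,Fe}, laminations are excluded by studying actions on trees, with no invariant metric or orientation. The main new step is the following.

\begin{theorem}\label{tree}
Let $A=-RL$ or $A=-RLRL$, and suppose that $p\ge2$ and $|p-2q|\le1$. Then every action of $\pi_1(M_{p/q})$ by homeomorphisms on a tree has a global fixed point.
\end{theorem}

Our proof does not follow the axes of a pair of generators. We map the vertices of the lifted monodromy triangulation of $N$ equivariantly to the tree and its ends, and record the shape spanned by each tetrahedron. These shapes obey a rule at each edge. The rule is what remains of the matching equations for normal quadrilaterals \cite{To} when there are signs but no weights; for the weighted theory in punctured torus bundles see \cite{Seg}. Up to symmetry only four kinds of solution survive, and we exclude each of them.

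The existence half of the Main Theorem starts from the surfaces that Floyd and Hatcher \cite{FH} build from saddles along paths in the Farey graph. Constructing laminations in these bundles whose boundary slope varies with the holonomy is an idea of Hatcher \cite{Hat}, and we claim no novelty for the construction. We prove the version we need, since the classification depends on the exact range of slopes and on essentiality after filling.

\section{The group}\label{group}

Let $\Sigma$ be the torus $\RR^2/\ZZ^2$ with the origin blown up to its circle of directions. Then $N$ is the quotient of $\Sigma\times\RR$ by $(x,t)\mapsto(Ax,t+1)$. Write $A=(-1)^\nu w$ with $\nu\in\{0,1\}$.

Each of $R,L,w$ has a unique lift with fixed points to the universal cover of the circle of directions. We denote the lifts by the same letters. The lift of $w$ is the product of the lifts of its letters. The element $Z=(RL^{-1}R)^2$ is the clockwise half turn. Let $\gamma\in\pi_1(\partial N)$ be the counterclockwise full turn, and let $\tau\in\pi_1(\partial N)$ raise $t$ by one and act on lifted directions by
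$$\Phi=Z^\nu w .$$
The degeneracy locus is the suspension of an eigenline, so it is as described in the introduction. Reflection in the diagonal of $\RR^2$ exchanges $R$ and $L$. When $\nu=1$ it replaces $q$ by $p-q$.

The group of all lifts of elements of $SL_2(\ZZ)$ is the braid group on three strands, with standard generators $R,L^{-1}$. It is also the group of automorphisms of $\pi_1(\Sigma)=\langle\alpha,\beta\rangle$ fixing $\gamma=\alpha\beta\alpha^{-1}\beta^{-1}$, where
$$R:(\alpha,\beta)\mapsto(\alpha,\beta\alpha),\qquad L:(\alpha,\beta)\mapsto(\alpha\beta,\beta).$$
The images of $\alpha,\beta$ under a word are found by performing these operations on pairs, reading the word from left to right. One checks that $Z^{-2}$ is $g\mapsto\gamma g\gamma^{-1}$, in agreement with the orientation of $\gamma$. Thus
$$\gl=\pi_1(M_{p/q})=\langle\,\alpha,\beta,\tau\mid \tau\alpha\tau^{-1}=\Phi(\alpha),\ \ \tau\beta\tau^{-1}=\Phi(\beta),\ \ \tau^p\gamma^q=1\,\rangle .$$
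Conjugating $\Phi$ only changes the basis $\alpha,\beta$. The image of $\pi_1(\partial N)$ in $\gl$ has a generator $\kappa$ with
$$\gamma=\kappa^{p},\qquad \tau=\kappa^{-q},\qquad \tau^2\gamma=\kappa^{p-2q}.$$

The element $Z$ is central, and the braid relation gives $ZL=R^2L^{-1}R^2$ and $L^{-1}R^kL=R^{-1}L^{-k}R$. Writing $\sim$ for conjugacy, we obtain
\begin{gather}
ZR^aLR^bL^c=R^{a+2}L^{-1}R^{b+2}L^c,\qquad ZR^aLR^bLR^cL\sim R^{c+1}LR^{a+1}L^{-b-2},\label{long}\\
ZR^aL\sim R^{a+4}L^{-1},\qquad ZRLRL\sim R^3L^{-3}.\label{short}
\end{gather}

\head{Notation} $-$ Groups act on the left.

\section{Outline of the proof}

We use three earlier results.

\begin{itemize}
\item[(F1)] If the filling slope meets the degeneracy locus at least twice, then $M_{p/q}$ has an essential lamination, namely the suspended stable lamination \cite{GO}.
\item[(F2)] If a closed orientable $3$-manifold has an essential lamination, then its fundamental group is infinite and torsion free \cite{GO}, and it acts on a tree with no global fixed point \cite{Fe}.
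\item[(F3)] If $A=-R^aL$ or $-RL^a$ with $a\ge2$, and if $p\ge3$ and $|p-2q|=1$, then every action of $\gl$ on a tree has a global fixed point \cite{Fe}.
\end{itemize}

By (F1) we need only consider $(p,q)=(1,0)$ when $\nu=0$, and $|p-2q|\le1$ when $\nu=1$. The work is divided as follows.

\begin{itemize}
\item Cases O, A, B and C prove Theorem \ref{tree}. They treat the four kinds of pattern found in Lemma \ref{patterns}.
\item Case S shows that the manifolds in 2) and 3) are laminar free and not hyperbolic. It does the same for the fillings with $(p,q)=(2,1)$ of $-R^aL$ and $-RL^a$.
\item Case E constructs an essential lamination in every remaining filling that is not on the list.
\end{itemize}

Together with (F1)--(F3), these prove the Main Theorem.

\section{Preliminaries}

\head{Trees}

A tree $T$ is a real tree regarded as a topological space; we use only its segments. A homeomorphism without fixed points has an {\em axis}, a line on which it acts freely. Its nonzero powers also have no fixed points and have the same axis. Let $\overline T$ be $T$ together with its ends. Every homeomorphism fixes a point of $\overline T$.

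Any three points of $\overline T$ have a {\em median}, the point common to the three segments joining them. Two points $x,y\ne z$ lie in the same {\em direction} at $z$ if $z\notin[x,y]$. For four points there are two possibilities. Either the four medians coincide, or there is a unique splitting into two pairs spanning disjoint segments. In the second case the two triples containing the first pair have one median, and the two triples containing the second pair have another.

Given a root $o\in\overline T$, write $x\le y$ if $y\in[x,o]$. The least upper bound $x\vee y$ is the median of $x,y,o$. We use two facts repeatedly:
\begin{itemize}
\item points with a common lower bound are comparable;
\item points $x,y<z$ lie in the same direction at $z$ if and only if $x\vee y<z$.
\end{itemize}
A {\em chain} is a totally ordered subset.

\head{The triangulation}

From here to the end of Case C, assume that $A=-(RL)^r$ with $r=1$ or $2$, that $p\ge2$ and $|p-2q|\le1$, and that $\gl$ acts on a tree $T$ with no global fixed point. Note that
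\begin{equation}\label{range}
0<q<p\le 3q .
\end{equation}

We recall the monodromy triangulation of $N$ \cite{FH,Gu}. Put $v_0=(1,0)$, $v_1=(1,1)$ and $v_{k+2}=v_{k+1}+v_k$ for all $k\in\ZZ$, so that $RLv_k=v_{k+2}$. A {\em $k$-edge} is a lift to $\widetilde\Sigma$ of the straight arc of $\Sigma$ parallel to $v_k$. The edges of indices $k-1,k,k+1$ form an ideal triangulation of $\widetilde\Sigma$, called {\em level $k$}. Between levels $k$ and $k+1$ lies {\em layer $k$} of tetrahedra of $\widetilde N$. Each of these is a parallelogram with two $k$-edges and two $(k+1)$-edges as sides. Its lower diagonal is a $(k-1)$-edge and its upper diagonal is a $(k+2)$-edge. The group $\pi_1(\Sigma)$ is transitive on each layer, on the $k$-edges for each $k$, and on the ideal vertices.

Let $c$ be the ideal vertex fixed by $\tau$ and $\gamma$. The vertices of its link are the edges leaving $c$, that is, the lifts of the directions $\pm v_k$. The lifted eigendirections cut the line of directions into sectors. Number these counterclockwise, with $v_0$ in sector $0$. Sector $j$ contains one lift of $\pm v_k$ for each $k\equiv j \pmod 2$, which we call $[k,j]$. For even $j$, the direction $[k,j]$ turns counterclockwise as $k$ increases. We have
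$$\gamma[k,j]=[k,j+4],\qquad \tau[k,j]=[k+2r,j-2].$$

The vertices in sectors $j$ and $j+1$ form {\em ladder $j$}. It has one vertex $x_k$ of each index $k$. The triangles of the link are the triples of consecutive vertices of a ladder, and the edges $x_kx_{k+1}$ are its {\em rungs}. The corners of a parallelogram are $\pm(v_k,v_{k+1},v_{k+2})$ and $\pm(v_{k-1},-v_k,v_{k+1})$. So the triangles belonging to layer $k$ are
$$(x_k,x_{k+1},x_{k+2})\ \text{ in even ladders},\qquad (x_{k-1},x_k,x_{k+1})\ \text{ in odd ladders}.$$

For even $l$, the $l$-edges cut $\widetilde\Sigma$ into {\em $l$-strips}, each covering an annulus. For odd $j$, let $S(l,j)$ be the strip lying between $[l,j-1]$ and $[l,j+1]$ at $c$. These two edges are consecutive on one side of the strip. A generator $\eta_{l,j}$ of the stabilizer of the strip in $\pi_1(\Sigma)$ takes the edge $[l,j+1]$ to the edge $[l,j-1]$, sending the end at $c$ to the end away from $c$. In particular
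\begin{equation}\label{eta}
\eta_{l,j}\,S(l,j)=S(l,j),\qquad \eta_{l,j}\,S(l,j+2)=S(l,j-2).
\end{equation}
A $0$-edge crosses no edge of index $\pm2$, and from the order of the directions we see that
\begin{equation}\label{inside}
\text{the edge $[0,j]$ lies in $S(2,j-1)$ and in $S(-2,j+1)$.}
\end{equation}

\head{Patterns}

Choose a point $f(c)\in\overline T$ fixed by $\kappa$. Take it in $T$ if possible, and otherwise take an end of the axis of $\kappa$. Then $f(gc)=gf(c)$ defines an equivariant map from the ideal vertices to $\overline T$. We do not assume that it is injective. The {\em median of a face} is the median of the images of its vertices.

Root $\overline T$ at $f(c)$. For a vertex $x$ of the link, let $f(x)$ be the image of the other end of the edge $x$. The {\em height} of an edge $xy$ of the link is $|xy|=f(x)\vee f(y)$, the median of the corresponding face.

\begin{define}
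Layer $k$ has type $t_k=\tO$ if the four faces of its tetrahedra have the same median. Otherwise the vertices of a tetrahedron split into two pairs, which are opposite edges. We put $t_k=\tD$ if these are the $k$-edges, $t_k=\tU$ if they are the $(k+1)$-edges, and $t_k=\tH$ if they are the diagonals. The {\em pattern} of $f$ is the cyclic word $t_0t_1t_2t_3$.
\end{define}

This makes sense because $t_{k+2r}=t_k$. In a link triangle of type $\tO$ the three heights are equal. Any other triangle has an {\em apex} $x$, meaning that its vertices $x,y,z$ satisfy
$$|xy|=|xz|>|yz| .$$
In layer $k$ the apex is $x_k$ for type $\tD$, is $x_{k+1}$ for type $\tU$, and is the third vertex for type $\tH$.

Two symmetries of $N$ reduce the number of cases. The linear map $v_k\mapsto v_{k+1}$ induces $[k,j]\mapsto[k+1,1-j]$. It shifts the pattern and replaces $q$ by $p-q$, which preserves our hypotheses. The linear map $v_k\mapsto(-1)^kv_{-k}$, together with reversal of the base circle, induces $[k,j]\mapsto[-k,-j]$. We call it the {\em reversal}. It inverts $\tau$ and $\gamma$, so it preserves the filling. It takes layer $k$ to layer $-k-1$ and exchanges $\tU$ and $\tD$.

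\begin{lemma}\label{patterns}
The pattern of any equivariant map is one of
$$\tO\tO\tO\tO;\qquad \tU\tU\tU\tU,\ \ \tD\tD\tD\tD;\qquad \tU\tH\tU\tH,\ \ \tD\tH\tD\tH;\qquad \tU\tD\tH\tH,\ \ \tU\tD\tH\tO,\ \ \tU\tD\tO\tH .$$
\end{lemma}

\begin{proof}
A vertex of index $k$ lies in an even ladder $(x_i)$ and in an odd ladder $(x_i')$, with $x_k=x_k'$ and $x_{k\pm2}=x'_{k\pm2}$. Go once around it. On passing from a neighbor $y$ to the next neighbor $z$, the height of the edge to that neighbor rises if $z$ is the apex, falls if $y$ is the apex, and is otherwise unchanged. The six steps are:
$$\begin{array}{c|c|c|c}
\text{step}&\text{layer}&\text{rises for}&\text{falls for}\\ \hline
x_{k-2}\to x_{k-1}&k-2&\tU&\tD\\
x_{k-1}\to x_{k+1}&k-1&\tH&\tD\\
x_{k+1}\to x_{k+2}&k&\tH&\tU\\
x'_{k+2}\to x'_{k+1}&k+1&\tD&\tU\\
x'_{k+1}\to x'_{k-1}&k&\tH&\tU\\
x'_{k-1}\to x'_{k-2}&k-1&\tH&\tD
\end{array}$$
The height returns to its initial value, so it rises somewhere if and only if it falls somewhere. Hence any four consecutive types $abcd$ satisfy
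$$\big(\,a=\tU\ \text{ or }\ d=\tD\ \text{ or }\ \tH\in\{b,c\}\,\big)\iff\big(\,\tD\in\{a,b\}\ \text{ or }\ \tU\in\{c,d\}\,\big).\eqno{(*)}$$

If neither $\tU$ nor $\tD$ occurs, then by $(*)$ neither does $\tH$.

Suppose that $\tU$ occurs and $\tD$ does not. By $(*)$ with $a=\tU$, each $\tU$ has another $\tU$ opposite to it or just before it. It follows that the pattern has the form $\tU x\tU y$. Applied to $x\tU y\tU$, the rule gives $x=\tU$ or $y=\tH$. Likewise $y=\tU$ or $x=\tH$. So $x=y=\tU$ or $x=y=\tH$. The reversal handles the case where $\tD$ occurs and $\tU$ does not.

Suppose that both occur. In a pattern $\tU x\tD y$ the rule gives $x=\tD$ or $y=\tU$, so some $\tU$ and some $\tD$ are adjacent. In a pattern $\tU xy\tD$ it again gives $x=\tD$ or $y=\tU$. So some $\tU$ is followed by a $\tD$, and the pattern is $\tU\tD xy$. Applied to $\tD xy\tU$, the rule shows that one of $x,y$ is $\tH$. Applied to $y\tU\tD x$, it shows that the other is neither $\tU$ nor $\tD$.
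\end{proof}

\section{Case O $-$ all medians coincide}

If the pattern is $\tO\tO\tO\tO$, then all faces have the same median, and $\gl$ fixes it. The next lemma excludes this. It is a statement about actions on a line, in the spirit of \cite{RSS,RS}.

\begin{lemma}\label{end}
The median of a face is never fixed by $\gl$.
\end{lemma}

\begin{proof}
Such a median $o$ would be an end, hence a value of $f$, hence equal to $f(c)$ by invariance. By the choice of $f(c)$, the element $\kappa$ acts freely and $o$ is an end of its axis. Order the axis so that $\kappa$ is increasing. Near $o$, each element of $\gl$ maps the axis into itself preserving order. Write $g<g'$ if $gx<g'x$ for all $x$ in the axis near $o$. This partial order is invariant under left and right multiplication.

Put $s=\tau^{-1}$. By (\ref{range}), $1<s<\gamma$. By (\ref{short}) we may choose $\alpha,\beta$ so that $s^{-1}\beta s=\beta\alpha^n$, with $n=5$ or $3$. Let $g_1=\alpha$ and $g_2=\beta\alpha^{-1}\beta^{-1}$. Then
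$$g_1^n=(\beta^{-1}s^{-1}\beta)\,s<s,\qquad g_2^n=(\beta s^{-1}\beta^{-1})\,s<s .$$
At each point $x$, either $g_i^2x\le x$ or $g_i^2x\le g_i^nx$. Therefore $g_i^2<s<\gamma=g_1g_2$ for $i=1,2$. Cancelling gives both $g_1<g_2$ and $g_2<g_1$, a contradiction.
\end{proof}

\section{Case A $-$ the pattern $\tU\tU\tU\tU$}

By the reversal, this case also covers $\tD\tD\tD\tD$. The argument is a count of prongs, as in Case B.2.4 of \cite{Fe}.

In an even ladder,
$$|x_kx_{k+1}|=|x_{k+1}x_{k+2}|>|x_kx_{k+2}| .$$
So for even $j$ all rungs of ladder $j$ have the same height $z_j$, and its other edges are strictly lower. In an odd ladder,
\begin{equation}\label{odd}
|x_{k-1}x_k|<|x_kx_{k+1}|=|x_{k-1}x_{k+1}| .
\end{equation}

The element $\delta=\tau^2\gamma$ preserves each ladder and adds $4r$ to the indices. By (\ref{odd}) it acts nontrivially, so $p\ne2q$. Hence $\delta=\kappa^{\pm1}$, and $\tau$ is a power of $\delta$ in $\gl$. As $\delta$ fixes $z_j$, so does $\tau$. But $\tau z_j=z_{j-2}$, so all the $z_j$ equal one point $z$.

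Let $j$ be odd. The edges $x_{k-1}x_{k+1}$ of ladder $j$ also belong to even ladders, so by (\ref{odd}) every edge of ladder $j$ has height less than $z$. Therefore $f$ maps all vertices of ladder $j$ into a single direction $\mathcal U_j$ at $z$. This direction is preserved by $\delta$, hence by $\tau$. So $\mathcal U_{-1}=\tau\,\mathcal U_1=\mathcal U_1$.

A rung of ladder $0$ has one end in ladder $-1$ and the other in ladder $1$. Its height is therefore less than $z$, a contradiction.

\section{Case B $-$ the pattern $\tU\tH\tU\tH$}

Using the symmetries, which also cover $\tD\tH\tD\tH$, assume that $t_k=\tU$ for even $k$ and $t_k=\tH$ for odd $k$.

Let $l$ be even. We claim that all faces of level $l-1$ in a given $l$-strip have the same median. Two such faces sharing an $(l-2)$-edge are the lower faces of a tetrahedron of type $\tH$, so their medians agree. Two such faces sharing an $(l-1)$-edge are joined around that edge through three tetrahedra, of layers $l-2$, $l-3$, $l-2$. In each of these the edge is one of the two pairs of the splitting, so the median does not change. This proves the claim.

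Let $y(l,j)$ be the median so attached to $S(l,j)$. For even $j$, ladder $j$ gives
$$y(l,j-1)=|x_{l-2}x_l|\ <\ |x_{l-1}x_l|=y(l,j+1)\ <\ |x_lx_{l+1}|=|x_{l+1}x_{l+2}|=y(l+2,j+1).$$
Thus $y(l,j)$ is strictly increasing in both variables. Any two of these points have a common lower bound, so they form a chain $Y$. It is invariant under $\kappa$. Since $\gamma=\kappa^p$ moves every point of $Y$ up, so does $\kappa$.

Put $z=y(0,1)$ and $\eta=\eta_{0,1}$. By (\ref{eta}) and (\ref{inside}), $\eta$ fixes $z$ and
$$\eta\,y(0,3)=y(0,-1),\qquad \eta\,y(2,1)=y(2,-1),\qquad \eta\,y(-2,3)=y(-2,1).$$
The chain $Y$ determines an upper and a lower direction at $z$. By the first equation, $\eta$ takes the upper direction to the lower one. The point $y(2,1)$ is above $z$. So is $y(-2,3)$, because its image is below $z$. Hence $\eta$ reverses the order of these two points, and
$$\text{either}\quad y(-2,3)\le y(2,1)\qquad\text{or}\quad y(-2,1)\le y(2,-1).$$
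In both cases there is $j$ with
\begin{equation}\label{key}
y(-2,j+2)\le y(2,j).
\end{equation}

\head{Situation I} $-$ $r=2$. The left side of (\ref{key}) is $\tau^{-1}y(2,j)=\kappa^qy(2,j)$. So $q\le0$, contrary to (\ref{range}).

\head{Situation II} $-$ $r=1$. Here
$$\kappa^{3q-p}\,y(2,j)=\tau^{-3}\gamma^{-1}y(2,j)=y(-4,j+2)<y(-2,j+2)\le y(2,j).$$
So $p>3q$, again contrary to (\ref{range}). The same inequality arises for actions on a line in Case R.2 of \cite{Fe}.

\section{Case C $-$ the patterns containing $\tU\tD$}

These patterns do not have period two, so $r=2$. After a shift,
$$t_{-1}=\tU,\qquad t_0=\tD,\qquad t_1,t_2\in\{\tH,\tO\}.$$

Let $l\equiv2\pmod4$. Two adjacent faces of level $l$ in an $l$-strip are either the upper faces of a tetrahedron of layer $l-1$ or the lower faces of one of layer $l$. These layers have type $\tH$ or $\tO$. So all faces of level $l$ in the strip have the same median. Let $y(l,j)$ be the median attached to $S(l,j)$. Let $Y_l$ be the set of these points for fixed $l$, and let $Y$ be the union of the rows $Y_l$.

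The points $y(l,j)$ and $y(l,j+2)$ lie on the segment from $f([l,j+1])$ to $f(c)$. The element $\eta_{l,j}$ maps this segment onto the one from $f(c)$ to $f([l,j-1])$, reversing the order. By (\ref{eta}), $y(l,j-2)$ compares with $y(l,j)$ in the same way as $y(l,j)$ compares with $y(l,j+2)$. Also $\tau y(l,j)=y(l+4,j-2)$. So as functions of $j$ the rows are all constant, all strictly increasing, or all strictly decreasing.

Let $e$ be a $0$-edge. By the table in Lemma \ref{patterns}, the six faces containing $e$ have a common median $m_e$. Let $y_e^+$ be the median of the upper faces of the tetrahedron with lower diagonal $e$. Let $y_e^-$ be the median of the lower faces of the tetrahedron with upper diagonal $e$. If $e=[0,j]$, then by (\ref{inside}) and the types of these tetrahedra,
\begin{equation}\label{ye}
y_e^-=y(-2,j+1),\qquad y_e^+=y(2,j-1)=\tau y_e^-,\qquad y_e^\pm\le m_e .
\end{equation}
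By equivariance, whatever we prove about all $0$-edges at $c$ holds at both ends of every $0$-edge.

\head{Case C.1} $-$ $Y$ is a chain.

Suppose first that the rows are constant. Adjacent $2$-strips then have the same median, so $\pi_1(\Sigma)$ fixes $y(2,1)$. As $\kappa$ preserves the chain and $\kappa^p$ fixes this point, so does $\kappa$. This contradicts Lemma \ref{end}.

By the reversal we may now assume that the rows are decreasing. Then $\gamma$ moves the points of $Y$ down, so $\tau=\kappa^{-q}$ moves them up. Let $e=[0,j]$ have ends $c,c'$. The tetrahedron with lower diagonal $e$ has $2$-edges $cb$ and $c'b'$, and upper diagonal $bb'$. The edge $cb$ is $[2,j]$. Hence
$$f(b)\le y(2,j+1)<y_e^+\qquad\text{and}\qquad y_e^-<y_e^+ .$$
Since $Y$ is a chain, $f(b)$ and $y_e^-$ lie in the same direction at $y_e^+$. The same argument at $c'$ shows that $f(b')$ lies in this direction too. But $y_e^+$ is the median of a face containing $bb'$, so it belongs to $[f(b),f(b')]$. This is a contradiction.

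\head{Case C.2} $-$ $Y$ is not a chain.

We first show that points in adjacent rows are never comparable. Suppose that $y\le y'$ with $y\in Y_l$ and $y'\in Y_{l\pm4}$. Choose $\gamma_1\in\{\gamma,\gamma^{-1}\}$ with $y\le\gamma_1y$. For large $n$, the element $g=\tau^{\pm1}\gamma_1^n$ satisfies $y\le y'\le gy$. The points $g^i\gamma_1^ky$ are then nondecreasing in $i$ and in $k$, and every point of $Y$ lies above one of them. So any two points of $Y$ have a common lower bound, and $Y$ is a chain, contrary to assumption.

Since each row is a chain, it follows that
$$z=y\vee y'\qquad (y\in Y_{-2},\ y'\in Y_2)$$
does not depend on $y,y'$ and lies strictly above both rows. In particular $\gamma z=z$, and so $\tau^pz=z$. The points $z$ and $\tau z$ both lie above $Y_2$, so they are comparable, and therefore equal. Thus $\kappa$ fixes $z$, and $z$ lies strictly above all of $Y$.

Define a second equivariant map by $f'(gc)=gz$. Consider a face of level $l\equiv2\pmod4$, with median $y$ for $f$. Each of its vertices $b$ satisfies $f'(b)\in(y,f(b)]$. So its median for $f'$ is still $y$.

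Let $e$ be a $0$-edge with ends $c,c'$. By (\ref{ye}), the point $f'(c)=y_e^+\vee y_e^-$ is the median of $y_e^+,y_e^-,m_e$. This description is symmetric in $c$ and $c'$, so $f'(c')=f'(c)=z$. For $f'$, the faces containing $e$ therefore have median $z\ne y_e^\pm$. Hence layers $1$ and $-2$ have type $\tH$ for $f'$. By Lemma \ref{patterns}, layers $-1$ and $0$ have types $\tU$ and $\tD$ for $f'$.

So for $f'$ all six link triangles around $e$ have apex $e$. The six sides of the hexagon they form have heights less than $z$. Consecutive sides share a vertex, so these heights all lie in one direction at $z$. Two of them are $y_e^+$ and $y_e^-$. This contradicts $y_e^+\vee y_e^-=z$.

\medskip
All patterns have been excluded, and Theorem \ref{tree} is proved.

\section{Case S $-$ groups with center or torsion}

The manifolds in this case are Seifert fibered or reducible, and could be treated with \cite{Br,Na}. A direct argument is shorter. Its second half adapts a familiar argument of Serre \cite{Se}.

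\begin{lemma}\label{center}
Let $G$ be generated by $g_1,g_2$, and suppose that $g_1^i=g_2^j=h$ and $(g_1g_2)^k=h^l$, with $i,j,k\ge1$. Put $\rho=l/k$. Assume either that $\rho\le1/j$, or that $\rho>1$ and $i,j\ge2$. Then every action of $G$ on a tree has a global fixed point.
\end{lemma}

\begin{proof}
The element $h$ is central. Suppose that it acts freely. Then $G$ preserves its axis, which we order so that $h$, and hence $g_1$ and $g_2$, move every point up. From $g_1g_2>g_2$ we get $h^{lj}>h^k$, so $\rho>1/j$. Hence $\rho>1$ and $i,j\ge2$. Now $(g_1g_2h^{-1})^k=h^{l-k}$ moves every point up, so $g_1g_2>h$. Also $h\ge g_1^2$ and $h\ge g_2^2$. Cancelling gives $g_2>g_1$ and $g_1>g_2$, which is absurd.

So $h$ has a fixed point, and then so do $g_1$ and $g_2$. Suppose that they have none in common. Choose $x_1,x_2$, fixed by $g_1,g_2$ respectively, so that neither element has a fixed point in $(x_1,x_2)$. The $g_1$-orbit of $x_2$ is finite, since $hx_2=x_2$. The intersection of the segments $[x_1,g_1^nx_2]$ is a segment $[x_1,x]$ with $g_1x=x$, so $x=x_1$. Thus $g_1$ moves the direction at $x_1$ containing $x_2$. Likewise $g_2$ moves the direction at $x_2$ containing $x_1$. The path through
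$$x_1,\quad x_2,\quad g_2x_1,\quad g_2g_1x_2,\quad g_2g_1g_2x_1,\quad\dots$$
therefore never backtracks, and $(g_2g_1)^kx_1\ne x_1$. But $(g_2g_1)^k=h^l$ fixes $x_1$.
\end{proof}

We show that each group in this case either satisfies Lemma \ref{center} or is a free product of two finite cyclic groups. By (F2) the manifold is then laminar free. It is not hyperbolic, since its group has nontrivial center or is generated by elements of finite order. The reflection in section \ref{group} lets us omit the words with $R$ and $L$ exchanged.

\head{Case S.1} $-$ $(p,q)=(1,0)$.

Here $\tau=1$ in $\gl$. If $\Phi=R^aL^b$, then $\gl=\ZZ_a*\ZZ_b$. Suppose next that
$$\Phi=R^jL^{-\epsilon}R^iL^n,\qquad \epsilon=\pm1,\quad i,j\ge1 .$$
Put $\beta'=\beta\alpha^j$ and $\alpha'=\alpha\beta'^{-\epsilon}$. The relations of $\gl$ are $\beta=\beta'\alpha'^i$ and $\alpha=\alpha'\beta^n$. With $g_1=\alpha'^{-1}$ and $g_2=\alpha$ they become
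$$g_1^i=g_2^j=\beta^{\epsilon n-1},\qquad g_1g_2=\beta^n .$$
In particular $g_1,g_2$ generate $\gl$. If $\epsilon n=1$, then $\gl=\ZZ_i*\ZZ_j$. Otherwise we have the relations of Lemma \ref{center} with $\rho=n/(\epsilon n-1)$. By (\ref{long}) the possibilities are as follows.
\begin{itemize}
\item $A=-R^aLR^bL^c$. Here $\epsilon=1$, $n=c$ and $i,j\ge2$. We get $\rho=0$ if $c=0$, a free product if $c=1$, and $\rho>1$ if $c\ge2$.
\item $A=-R^aLR^bLR^cL$. Here $\epsilon=-1$ and $n=-b-2$, so $\rho<0$.
\item $A=R^aLR^bL^c$ with $b\ge1$. Here $\epsilon=-1$ and $n=c$, so $\rho\le0$.
\end{itemize}

\head{Case S.2} $-$ $A=-R^aL$ and $(p,q)=(2,1)$.

By (\ref{short}) take $\Phi=R^{a+4}L^{-1}$. Put $s=\tau^{-1}$, $u=s^{-1}\alpha$ and $t=u^{-1}su$. The two monodromy relations become
$$\beta=ts^{-1},\qquad \alpha^{a+4}=st^{-1}s^{-1}t .$$
The filling relation $\gamma=s^2$ becomes $usu^{-1}=t^{-1}$. So conjugation by $u$ permutes $s,t^{-1},s^{-1},t$ cyclically. It follows that
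$$(\alpha u)^2=(su^2)^2=u^4,\qquad \alpha^4=(su)^4=st^{-1}s^{-1}t\,u^4=\alpha^{a+4}u^4 .$$
The generators $g_1=\alpha^{-1}$ and $g_2=\alpha u$ thus satisfy $g_1^a=g_2^2=(g_1g_2)^4$. Lemma \ref{center} applies with $j=2$ and $\rho=1/4$.

\section{Case E $-$ existence of laminations}

We return to an arbitrary $A=(-1)^\nu w$, and assume $p\ge1$.

\begin{define}
A {\em path} of period $n\ge2$ is a sequence $(u_i)_{i\in\ZZ}$ in $\ZZ^2$, lying on one side of the contracting eigenline of $w$, such that
$$u_{i+n}=wu_i,\qquad \epsilon_i=\det(u_i,u_{i+1})=\pm1,\qquad |\det(u_{i-1},u_{i+1})|\ge2 .$$
Let $n_+$ and $n_-$ be the numbers of positive and negative $\epsilon_i$ in a period.
\end{define}

These are minimal edge paths in the sense of \cite{FH}.

\begin{proposition}[compare \cite{Hat}]\label{exist}
The manifold $M_{p/q}$ has an essential lamination if there is a path with
$$\Big\lceil\frac{\nu-n_+}{2}\Big\rceil<\frac qp<\Big\lfloor\frac{\nu+n_-}{2}\Big\rfloor .$$
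\end{proposition}

\begin{proof}
Call the two bounds $m_0$ and $m_1$, and put $e=2\nu-n_++n_-$. Both $e-4m_0$ and $4m_1-e$ belong to $\{n-2,n\}$. Since $m_0+1/p\le q/p\le m_1-1/p$, we have
\begin{equation}\label{pn}
\Big|\frac qp-\frac e4\Big|\le\frac n4-\frac1p .
\end{equation}
So $pn\ge4$, and equality forces $q/p=e/4$.

\head{Step 1} $-$ Saddles.

Rescale so that $N$ is the quotient of $\Sigma\times\RR$ by $(x,t)\mapsto(Ax,t+n)$. All choices below are made periodically. Let $V_i$ be a thin solid torus around a closed geodesic of $\Sigma\times\{i\}$ parallel to $u_i$. Let $P_i$ be the pair of pants that remains of $\Sigma\times\{i\}$ outside $V_i$.

Lift the directions of all the $u_i$ to a single interval of length a half turn. Let $\xi_i$ be the angle coordinate on lifted directions for which the basis $u_i,\epsilon_iu_{i+1}$ is orthonormal, a counterclockwise full turn adds $1$, and $\xi_i(u_i)=0$. Then $\xi_i(u_{i+1})=\epsilon_i/4$.

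The straight arcs parallel to $u_i$ and $u_{i+1}$ cut $\Sigma$ into an octagon. Their products with $[i,i+1]$ are two rectangles. The first meets $V_{i+1}$ and the second meets $V_i$. Remove the interiors of $V_i,V_{i+1}$ from $\Sigma\times[i,i+1]$ and cut along the rectangles. The result is a ball. Its boundary contains two disjoint disks, each made of the two copies of a rectangle joined by a band in the boundary of the solid torus it meets. The rest of the boundary is an annulus of eight pieces, lying in turn in
$$\partial N,\ \ P_i,\ \ \partial N,\ \ P_{i+1},\ \ \partial N,\ \ P_i,\ \ \partial N,\ \ P_{i+1}.$$

Foliate the ball as a product by octagons $D_\theta$, $0\le\theta\le1/4$, with the two disks as $D_0$ and $D_{1/4}$. We call these octagons {\em saddles}. We arrange that $D_\theta$ meets $\partial N$ in the vertical segments $\xi_i=\pm\theta,\ \frac12\pm\theta$ modulo $1$. Its two sides in $P_i$ are parallel to $u_i$ and join $\xi_i$ to $\frac12-\xi_i$. Its two sides in $P_{i+1}$ are parallel to $u_{i+1}$ and join $\xi_i$ to $-\xi_i$.

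\head{Step 2} $-$ Gluing.

Write $T_x$ for translation by $x$. Let $\Gamma$ be the one parameter group of M\"obius transformations of the circle $\RR/\ZZ$ fixing $\pm1/4$, lifted to $\RR$ with fixed points. Its elements commute with $\xi\mapsto\frac12-\xi$, and it is normalized by $T_{1/2}$.

From below and from above, $P_{i+1}$ is filled by a band of parallel arcs. Each edge of the band runs along an arc from $\partial\Sigma$ to $\partial V_{i+1}$, around a boundary circle, and back. For any $g_i\in\Gamma$, the rule
$$\xi_{i+1}=g_i(\xi_i-\epsilon_i/4)$$
takes the lower pairing of endpoints to the upper one. It is realized by an isotopy of $P_{i+1}$ taking the lower band to the upper band. For $g_i=1$, use an isotopy fixing the straight arc parallel to $u_{i+1}$. In general, follow this by sliding the arcs across the band. Join the two blocks by the trace of this isotopy in a thin collar.

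We obtain a foliation of $N-\bigcup V_i$. The leaves in the universal cover of $\partial N$ are parametrized by $\xi_0$, and $\gamma$ acts on them as $T_1$. The element $\tau$ takes a point with $\xi_0=\xi$ to a point with $\xi_n=\xi-\nu/2$. So $\tau^{-1}$ acts on the leaves as
$$h=T_{\nu/2}\ g_{n-1}T_{-\epsilon_{n-1}/4}\cdots g_0T_{-\epsilon_0/4}.$$
Since $T_{1/2}$ normalizes $\Gamma$, we can realize as $h$ any product of $n$ factors $g_iT_{e_i/4}$, where $g_i\in\Gamma$ and the $e_i$ are odd integers with sum $e$. Inserting $T_{1/4}T_{-1/4}$ if necessary, we can realize
$$T_{m_0}(gT_{1/4})^{e-4m_0}\qquad\text{and}\qquad T_{m_1}(gT_{-1/4})^{4m_1-e}\qquad(g\in\Gamma).$$

If $g$ has eigenvalues $\mu^{\pm1}$, then $gT_{\pm1/4}$ has trace $(\mu+\mu^{-1})/\sqrt2$. As the trace runs through $[\sqrt2,2)$, this map is conjugate to $T_{\pm x}$, with $x$ running through $(0,1/4]$. So we can make $h$ conjugate to the translation by any number in $(m_0,e/4]$ or $[e/4,m_1)$. Choose the $g_i$ so that $h^p=T_q$. All leaves in $\partial N$ are then circles of the filling slope, and we cap them with meridian disks.

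\head{Step 3} $-$ The lamination.

The only leaves reaching the tori $\partial V_i$ are those containing the rectangles. They form a surface $S$, which meets each $\partial V_i$ in a single closed curve $\sigma_i$. This curve is homotopic to a loop made of two arcs of $\partial\Sigma$ and the straight arcs parallel to $u_{i+1}$ and $u_{i-1}$, which cross the core of $V_i$ in opposite directions. Its class in $H_1(\Sigma)$ is
$$\pm(\epsilon_iu_{i+1}+\epsilon_{i-1}u_{i-1})=\pm\det(u_{i-1},u_{i+1})\,u_i .$$
So $\sigma_i$ winds at least twice around $V_i$.

If $pn>4$, split the foliation open along $S$ to obtain a lamination $\lambda$ of $M_{p/q}$. Its completed complement $W$ is the union of the $V_i$ and an $I$-bundle $J$ over $S$, glued along annuli $C_i$ with cores $\sigma_i$. If $pn=4$, then by (\ref{pn}) we can take all $g_i=1$. In this case let $\lambda$ be the closed connected surface formed by the saddles $D_{1/8}$ and their meridian disks. Then $W$ has the same description, since the other saddles only add a collar.

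Every leaf of $\lambda$ is tiled by saddles and meridian disks. Collapsing the disks to points gives a tiling by squares with $pn$ corners at each vertex. A closed leaf with $k$ saddles therefore has Euler characteristic
$$k\Big(\frac4{pn}-1\Big).$$
So no leaf is a sphere or a projective plane, and if $pn>4$ no leaf is a torus. No component of $S$ is a disk, because that would give a sphere in $\partial W$.

It follows that the annuli $C_i$ are incompressible both in $J$ and in the $V_i$. These pieces are irreducible, so $W$ is irreducible. In each piece, the part of $\partial W$ that it contains is incompressible and end incompressible. Moreover a spanning arc of $C_i$ cannot be homotoped into $\partial W$, with fixed endpoints, within a piece. For $J$ this holds because it is an $I$-bundle. For $V_i$ it holds because $\sigma_i$ winds at least twice.

Suppose that $D$ is a compressing or end compressing disk for $\partial W$, meeting the annuli in as few components as possible. There are no circles of intersection. If there are arcs, an outermost one cuts off a compact disk lying in one piece. By the last paragraph this arc does not span its annulus, so it can be removed by an isotopy. Hence $D$ lies in one piece, which is impossible.

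Finally, if $pn=4$ and $\lambda$ bounded a solid torus, that solid torus would be a component of $W$ with compressible boundary. Therefore $\lambda$ is essential.
\end{proof}

\head{Finding paths}

A {\em marking} of the cyclic word $w$ is a choice of $2s\ge2$ disjoint subwords of length two, which are alternately $RL$ and $LR$.

\begin{lemma}\label{mark}
A marking gives a path with $n_+=s+n_L$ and $n_-=s+n_R$. Here $n_L$ counts the letters $L$ lying between a marked $LR$ and the next marked $RL$, and $n_R$ counts the letters $R$ lying between a marked $RL$ and the next marked $LR$.
\end{lemma}

\begin{proof}
Read the word $\cdots www\cdots$, carrying a basis $(x,y)$ of determinant one that is standard at the start of one copy of $w$. The letter $R$ replaces $y$ by $x+y$, and $L$ replaces $x$ by $x+y$. All these vectors are images of nonnegative vectors under powers of $w$, so they lie on one side of the contracting eigenline.

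Follow one of the two vectors, switching from $x$ to $y$ in the middle of each marked $RL$ and back in the middle of each marked $LR$. Let $u_i$ be the successive values of the vector followed. A step has determinant $+1$ if it is a switch from $x$ to $y$ or a change of $x$. Otherwise it has determinant $-1$. This gives the values of $n_\pm$.

Suppose that $u_i$ is a value $x$ of the first vector; the other case is symmetric. While we stay at $u_i$ we read $k\ge0$ letters $R$, and the second vector changes from some $y$ to $y+kx$. The predecessor $u_{i-1}$ is $y$ if we arrived by a switch, and $x-y$ otherwise. The successor $u_{i+1}$ is $y+kx$ if we leave by a switch, and $y+(k+1)x$ otherwise. If $d$ of these two steps are switches, then $|\det(u_{i-1},u_{i+1})|=k+2-d$. The marked subwords are disjoint, so each switch contributes its own letter $R$. Hence $k\ge d$.
\end{proof}

Write $w=R^{a_1}L^{b_1}\cdots R^{a_k}L^{b_k}$ with positive exponents. To mark {\em around} a run of consecutive $L$-blocks is to mark the $RL$ where it begins and the $LR$ where it ends. Assume that $M_{p/q}$ is not covered by (F1) and is not on the list of the Main Theorem. We check that Proposition \ref{exist} applies.

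\head{Case E.1} $-$ $\nu=1$ and $p\ge2$.

Here $0<q/p<1$, so any marking will do. Both letters occur at least twice, since $w$ is not $R^aL$ or $RL^a$. If some block has length at least two, mark the subwords at its two ends. Otherwise $w=(RL)^k$ with $k\ge3$, and we mark around two consecutive $L$-blocks.

\head{Case E.2} $-$ $\nu=1$ and $p=1$.

By reflection assume $q=0$. We need $n_+\ge3$ and $n_-\ge1$. The words in 2) are those with $k=1$, those with $k=2$ and some $b_i=1$, and those with $k=3$ and all $b_i=1$. For any other word, the $L$-blocks can be divided into two runs, each containing at least two letters $L$. Marking around one run gives $n_L\ge2$.

\head{Case E.3} $-$ $\nu=0$ and $(p,q)=(1,0)$.

We need $n_+\ge2$ and $n_-\ge2$. The words in 3) are those with $k=1$ and those with $k=2$ and some exponent equal to $1$. If $k=2$ and all exponents are at least two, mark all four changes of letter, so that $s=2$. If $k\ge3$, mark around two consecutive $L$-blocks, so that $n_L,n_R\ge1$.

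\medskip
The proof of the Main Theorem is complete.

\section{Remarks}

The proof shows that a hyperbolic $M_{p/q}$ has an essential lamination if and only if its fundamental group acts on a tree without a global fixed point. Some hypothesis is needed here. By Case S.1, the filling $(1,0)$ of $-RL^2$ is laminar free and has group $\ZZ_2*\ZZ_3$. This is why (F3) is quoted only for $p\ge3$.

We have not reproved (F3). The rule behind Lemma \ref{patterns} holds at the edges of any ideal triangulation, but for $-R^aL$ the number of tetrahedra grows with $a$. It would be interesting to treat that family by the present method, and to try the method on other manifolds with few tetrahedra.

Case E produces laminations and not flows. We do not know whether every hyperbolic $M_{p/q}$ with an essential lamination also has a pseudo-Anosov flow. The classification for fibers of higher genus, also raised in \cite{Fe}, is not addressed here.

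\end{document}
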